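\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide,amssymb,amsmath,amsthm,hyperref}
\DeclareMathOperator{\tr}{Tr}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{{\rm d}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\Elo}{E_{\rm lo}}
\newcommand{\Ehi}{E_{\rm hi}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\kb}[2]{|#1\rangle\langle #2|}
\allowdisplaybreaks

\begin{document}

\title[2D Focusing Bose Gases Beyond the Blow-Up Time]{Bounce and Fragmentation of 2D Focusing Bose Gases Beyond the Blow-Up Time}
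\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the quantum dynamics of $N$ bosons in $\R^2$, with one or several components and pair potentials proportional to $-N^{2\beta-1}w(N^\beta x)$, at and after the blow-up time of the limiting nonlinear Schr\"odinger (NLS) equation. The initial state is a pure condensate which undergoes a pseudo-conformal collapse. For fixed populations and $0<\beta<1$, we prove that the gas stays condensed, shrinks to a radius of order $N^{-\beta/2}$, and expands again along the reflected NLS solution. For a coherent mixture of two components with different chemical potentials and $0<\beta<1/2$, we find a sharp transition. Condensation survives the collapse if $\beta<1/3$. If $\beta\ge1/3$, it is lost at the blow-up time, and the gas is described afterwards by a random solution of the NLS system. The relative phase of this solution is Gaussian for $\beta=1/3$ and uniformly distributed for $\beta>1/3$.
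\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Bose--Einstein condensate implodes when its interactions are sufficiently attractive. Experiments follow the gas through this event and record what remains \cite{Don}. The NLS equation gives no prediction for that stage, since its solution blows up. The many-body Schr\"odinger equation, however, is linear and has a unique global solution. One may therefore ask whether it selects a continuation of the NLS solution as $N\to\infty$, and whether the gas is still condensed after the collapse. We answer both questions for the collapse at critical mass.

We consider bosons with $m\ge1$ internal states, called species, and the Hamiltonian
\begin{equation}\label{H}
H_N=\sum_{j}\big(-\Delta_{x_j}+\Omega^2|x_j|^2\big)-\frac1N\sum_{i<j}a_{\sigma_i\sigma_j}w_\eps(x_i-x_j),\qquad \eps=N^{-\beta},
\end{equation}
on $\bigotimes_{\rm sym}^NL^2(\R^2;\mathbb C^m)$. Here $\sigma_j$ is the species of particle $j$, the matrix $a$ is real and symmetric, $\Omega\ge0$, and $w_\eps=\eps^{-2}w(\cdot/\eps)$. We assume that $w\ge0$ is a radial Schwartz function with $\int w=1$. The populations $n=(n_1,\dots,n_m)$ are conserved, and we write $H_{N,n}$ for the operator \eqref{H} on
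$$
\mathcal H_n=L^2_{\rm sym}(\R^{2n_1})\otimes\dots\otimes L^2_{\rm sym}(\R^{2n_m}).
$$
In $H_{N,n}$ we regard $N$ as a parameter and allow $\sum_\sigma n_\sigma\ne N$. The formal limit is the NLS system
\begin{equation}\label{NLS}
i\partial_t\psi_\sigma=(-\Delta+\Omega^2|x|^2)\psi_\sigma-\sum_\tau a_{\sigma\tau}|\psi_\tau|^2\psi_\sigma .
\end{equation}

Fix fractions $c_\sigma>0$ with $\sum_\sigma c_\sigma=1$. A \emph{profile} is a family $Q=(Q_1,\dots,Q_m)$ of positive radial functions in $H^1(\R^2)$ with $\|Q_\sigma\|_{L^2}=1$ such that, for some $\mu_\sigma>0$,
\begin{equation}\label{profile}
L_\sigma Q_\sigma=0,\qquad L_\sigma=-\Delta+\mu_\sigma-V_\sigma,\qquad V_\sigma=\sum_\tau a_{\sigma\tau}c_\tau Q_\tau^2 .
\end{equation}
Thus $Q$ is a critical point, under the mass constraints, of
$$
\mathcal E(u)=\sum_\sigma c_\sigma\int|\nabla u_\sigma|^2-\frac12\sum_{\sigma,\tau}a_{\sigma\tau}c_\sigma c_\tau\int u_\sigma^2u_\tau^2 .
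$$
On real vector-valued functions we use the scalar product $(f,g)=\sum_\sigma c_\sigma\int f_\sigma g_\sigma$. The second variation at $Q$ is the form $(f,\cL f)$ on the space $\cT$, where
$$
(\cL f)_\sigma=L_\sigma f_\sigma-2Q_\sigma\sum_\tau a_{\sigma\tau}c_\tau Q_\tau f_\tau,\qquad \cT=\{f: f_\sigma\perp Q_\sigma\text{ for all }\sigma\}.
$$
By symmetry, it vanishes on $\cK={\rm span}\{\partial_1Q,\partial_2Q,\Lambda Q\}$, where $\Lambda=1+x\cdot\nabla$. We call $Q$ \emph{nondegenerate} if $(f,\cL f)>0$ for all $f\in H^1\cap\cT\setminus\cK$. The basic example is $m=1$, $a_{11}=a_*$ and $Q=Q_0$. Here $a_*$ is the critical Gagliardo--Nirenberg coupling and $Q_0$ is the normalized Townes profile,
$$
-\Delta Q_0+Q_0=a_*Q_0^3,\qquad \|Q_0\|_{L^2}=1 .
$$
Examples with two components are given in Proposition \ref{prop:profiles}.

Every profile generates blow-up solutions. For a positive function $\lambda(t)$, put
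$$
u^\lambda_\sigma(t,x)=\frac1\lambda Q_\sigma\Big(\frac x\lambda\Big)\exp\Big(\frac{i\dot\lambda|x|^2}{4\lambda}\Big).
$$
Fix $b\in\R$ with $E_0:=b^2+4\Omega^2>0$, and define
$$
\ddot\ell+4\Omega^2\ell=0,\quad \ell(0)=1,\quad\dot\ell(0)=b,\qquad S_\sigma(t)=u_\sigma^{|\ell|}(t).
$$
On each interval where $\ell\ne0$, the functions $\sqrt{c_\sigma}\exp(i\mu_\sigma\int^t\ell^{-2})S_\sigma(t)$ solve \eqref{NLS}, with arbitrary constants of integration. They blow up at the zeros of $\ell$. For $t>0$, this happens once if $\Omega=0$ and $b<0$, and periodically if $\Omega>0$. For $m=1$ and $\Omega=0$, Merle \cite{M93} proved that these are, up to symmetries, all the $H^1$ blow-up solutions of minimal mass.

The static theory of collapse is well developed. The blow-up of NLS minimizers was described by Guo and Seiringer \cite{GS}, and that of many-body ground states by Lewin, Nam and Rougerie \cite{LNR}. Our starting point is the work of Nguyen \cite{Ng}, who treated ground states of two-component mixtures with fixed populations for $\beta<1/2$. More singular scalings were reached in \cite{NR,JV}, and point interactions in \cite{FS}. On the dynamical side, the 2D focusing NLS equation was derived below the collapse threshold in \cite{CH,JP,NN,Re}. Bo{\ss}mann, Dietze and Nam \cite{BDN} derived it for arbitrary attraction and $\beta<3/2$, on compact time intervals before the blow-up. Michelangeli and Schlein \cite{MS} had studied the approach to collapse for boson stars. To our knowledge, no earlier result describes the many-body state at or after the blow-up time.

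For the NLS equation itself, Merle \cite{M92} continued the minimal mass solution by approximating it with global solutions. He found that it is reflected, with a phase that depends on the approximating sequence. This \emph{loss of phase} was studied further in \cite{FK,MRS}; see \cite{Ru} for its relation to spontaneous stochasticity. We will see that in a quantum mixture the phase becomes random without any external noise, and we will determine its law.

\section{Main Results}

Let $Q$ be a nondegenerate profile. The results involve the constants
$$
I=\sum_\sigma c_\sigma\int|x|^2Q_\sigma^2,\qquad A=\sum_\sigma c_\sigma\int\nabla V_\sigma\cdot\nabla (Q_\sigma^2),\qquad m_w=\frac14\int|x|^2w,\qquad B=\frac{2m_wA}{I}.
$$
Differentiating \eqref{profile} gives $A=2\sum_{\sigma,i}c_\sigma\langle\partial_iQ_\sigma,L_\sigma\partial_iQ_\sigma\rangle$, so that $A,B>0$.

\subsection{The Case of Fixed Populations}

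Let
$$
\Psi_n(t)=e^{-itH_{N,n}}\bigotimes_\sigma S_\sigma(0)^{\otimes n_\sigma},
$$
and let $\gamma_\sigma(t)$ be the reduced density matrix, of trace one, of a particle of species $\sigma$. Put $\delta=n/N-c\in\R^m$ and $d=4\mu\cdot\delta/I$. The radius of the gas will be the solution of
\begin{equation}\label{ODE}
\ddot\lambda+4\Omega^2\lambda=\frac{2B\eps^2}{\lambda^5}-\frac d{\lambda^3},\qquad\lambda(0)=1,\quad\dot\lambda(0)=b .
\end{equation}

\begin{theorem}[Bounce]\label{thm:bounce}
Let $0<\beta<1$ and $\delta=o(N^{-\beta})$. For all $T>0$ and $\alpha<\min\{\beta,1-\beta\}$, and for every species $\sigma$,
\begin{equation}\label{uniform}
\sup_{0\le t\le T}\Big(1-\big\langle u_\sigma^\lambda(t),\gamma_\sigma(t)u_\sigma^\lambda(t)\big\rangle\Big)=O(N^{-\alpha}).
\end{equation}
Near each positive zero of $\ell$, the minimum of $\lambda$ is $(1+o(1))(B/E_0)^{1/4}N^{-\beta/2}$. For every $t\ge0$ with $\ell(t)\neq0$, before or after any number of collapses,
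\begin{equation}\label{reflected}
\lim_{N\to\infty}\tr\big|\gamma_\sigma(t)-\kb{S_\sigma(t)}{S_\sigma(t)}\big|=0 .
\end{equation}
\end{theorem}

\begin{remark}\leavevmode
\begin{itemize}
\item The estimate \eqref{uniform} includes the blow-up times. As usual, it implies the factorization of all higher reduced density matrices.
\item For $m=1$ and $\Omega=0$, the theorem covers every minimal mass blow-up solution, by \cite{M93} and Galilean invariance.
\end{itemize}
\end{remark}

\subsection{The Case of a Coherent Mixture}

Now let $m=2$, and let all particles occupy the same superposition of the two species. Define
$$
\psi_\theta(t)=\big(\sqrt{c_1}\,e^{i\theta}S_1(t),\sqrt{c_2}\,S_2(t)\big),\qquad P^{(k)}_\theta(t)=\kb{\psi_\theta(t)^{\otimes k}}{\psi_\theta(t)^{\otimes k}} .
$$
Let $\gamma_N^{(k)}(t)$ be the $k$-particle reduced density matrix of $e^{-itH_N}\psi_0(0)^{\otimes N}$. Denote by $\nu(t)$ the number of zeros of $\ell$ in $(0,t)$. With $\varpi_j=\int_0^1x^j(1-x^4)^{-1/2}\dd x$, we set
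\begin{align*}
\theta_N(t)&=(\mu_1-\mu_2)\Big[\frac{2\varpi_0\,\nu(t)}{(BE_0)^{1/4}}N^{\beta/2}+\frac1{E_0}\Big(b-\frac{\dot\ell(t)}{\ell(t)}\Big)\Big],\\
\Sigma(t)&=\frac{2\varpi_2\sqrt{c_1c_2}\,(\mu_1-\mu_2)^2}{I\,(BE_0)^{3/4}}\,\nu(t).
\end{align*}

\begin{theorem}[Fragmentation]\label{thm:frag}
Let $0<\beta<1/2$, $k\in\mathbb N$, and $t\ge0$ with $\ell(t)\ne0$. The following hold in trace norm as $N\to\infty$.
\begin{itemize}
\item[(i)] If $\beta<1/3$, or if $\Sigma(t)=0$, then $\gamma_N^{(k)}(t)=P^{(k)}_{\theta_N(t)}(t)+o(1)$.
\item[(ii)] If $\beta=1/3$, then
$$
\gamma_N^{(k)}(t)=\int_\R P^{(k)}_{\theta_N(t)+\Sigma(t)x}(t)\,\frac{e^{-x^2/2}}{\sqrt{2\pi}}\,\dd x+o(1).
$$
\item[(iii)] If $\beta>1/3$ and $\Sigma(t)>0$, then
$$
\gamma_N^{(k)}(t)\longrightarrow\frac1{2\pi}\int_0^{2\pi}P_\theta^{(k)}(t)\,\dd\theta .
$$
\end{itemize}
\end{theorem}

Note that $\Sigma(t)>0$ exactly when $\mu_1\ne\mu_2$ and a collapse has occurred. The next statement provides such profiles. We write $(ac)_\sigma=\sum_\tau a_{\sigma\tau}c_\tau$.

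\begin{proposition}\label{prop:profiles}
For $m=1$ and $a_{11}=a_*$, the function $Q_0$ and its dilates are nondegenerate profiles. For $m=2$, let $a^0$ satisfy $a^0_{12}>0$ and $(a^0c)_1=(a^0c)_2=a_*$. Then for every symmetric matrix $a$ near $a^0$ there is a number $\varkappa$ near $1$ such that $\varkappa a$ has a nondegenerate profile. For this profile, $\mu_1=\mu_2$ if and only if $(ac)_1=(ac)_2$.
\end{proposition}

\begin{remark}\leavevmode
\begin{itemize}
\item The largest eigenvalue of $\gamma_N^{(1)}(t)$ tends in the three cases to
$$
1,\qquad \tfrac12+\tfrac12\big((c_1-c_2)^2+4c_1c_2e^{-\Sigma(t)^2}\big)^{1/2},\qquad\max\{c_1,c_2\}.
$$
Hence condensation can be lost at a finite time independent of $N$, and the restriction to times before blow-up in results such as \cite{BDN} cannot be removed for mixtures. By comparison, a smooth instability is expected to destroy condensation only after a time of order $\log N$ \cite{HW}.
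\item The critical couplings of the totally attractive mixtures in \cite{Ng} are among the matrices $a^0$. Near them, they are the only critical couplings in Proposition \ref{prop:profiles} for which coherence survives when $\beta\ge1/3$.
\item We do not treat the log-log collapse at supercritical mass, nor the coherent mixture for $\beta\ge1/2$.
\end{itemize}
\end{remark}

\subsection{Methodology of the Proofs}

The exponent $1/3$ arises as follows. During a bounce, species $\sigma$ acquires the phase $\mu_\sigma\int\lambda^{-2}\dd t$. This is of order $\eps^{-1/2}$, and its derivative with respect to $\delta$ is of order $\eps^{-3/2}$. In a coherent mixture, $\delta$ fluctuates on the scale $N^{-1/2}$, so the relative phase fluctuates on the scale $N^{(3\beta-1)/2}$. Dephasing by number fluctuations is a familiar mechanism in physics \cite{CD}, and equations like \eqref{ODE} are known from formal modulation theory \cite{FP}.

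To justify this picture, we apply the lens transform (see \cite{Car}) with radius $\lambda$. We then have to follow a critical gas in a weak, slowly varying quadratic potential for a time of order $N^{\beta/2}$. An exponential Gr\"onwall bound is useless on this scale. We use three ingredients.

The first is a de Finetti estimate which compares the many-body energy with $\mathcal E$ up to an error of almost $1/N$. It is obtained by conditioning on a fraction of the particles. The idea of conditioning comes from \cite{BH}, whose theorem was applied to attractive gases in \cite{NR,JV}.

The second is a Lyapunov operator. The energy does not control translations and dilations. We control them through the current, which is bounded by the energy as in Banica's argument \cite{Ban}. An adiabatic corrector provides the extra precision needed for the phase.

The third deals with rare configurations which collapse before the rest of the wave function. We add a steep wall against them to the Lyapunov operator, and propagate a bounded function of that operator. The dynamics itself is not modified.

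\medskip
\noindent\textbf{Organization of the paper.} Section \ref{sec:frame} concerns the profiles, the radius and the moving frame. Section \ref{sec:static} contains the energy estimates. Theorems \ref{thm:bounce} and \ref{thm:frag} are proved in Section \ref{sec:dyn}.

\medskip
\noindent\textbf{Conventions.} We fix $T$, a sequence $\delta_N=o(\eps)$ and a number $0<\kappa<\frac1{20}\min\{\beta,1-\beta\}$. All estimates hold for large $N$, uniformly in $|\delta|\le\delta_N$. Vector-valued functions are multiplied componentwise. For symmetric operators, $\mathsf X=O(\mathsf Y)$ means $\pm\mathsf X\le C\mathsf Y$.

\section{The Profile and the Moving Frame}\label{sec:frame}

\subsection{Nondegenerate Profiles}

By elliptic theory, a profile is smooth and decays exponentially with all its derivatives. Harnack's inequality and gradient estimates give $|\nabla Q_\sigma|\le CQ_\sigma$. Scaling gives
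$$
\mathcal E(Q)=0,\qquad (\cL\Lambda Q)_\sigma=-2\mu_\sigma Q_\sigma.
$$
Let $q_\sigma=1-\kb{Q_\sigma}{Q_\sigma}$. Since $Q_\sigma$ is the ground state of $L_\sigma$ and $\mu_\sigma>0$,
\begin{equation}\label{gap}
\langle\psi,L_\sigma\psi\rangle=\int Q_\sigma^2|\nabla(\psi/Q_\sigma)|^2\ge C^{-1}\|q_\sigma\psi\|_{H^1}^2 .
\end{equation}
The essential spectrum of $\cL$ starts at $\min_\sigma\mu_\sigma>0$. Hence nondegeneracy implies
\begin{equation}\label{coercive}
(f,\cL f)\ge C^{-1}\|f\|_{H^1}^2\qquad\text{for }f\in\cT\ominus\cK .
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:profiles}]
Let $L_+=-\Delta+1-3a_*Q_0^2$. By \cite{W,Kw}, $L_+\ge0$ on $\{Q_0\}^\perp$ and $\ker L_+={\rm span}\{\partial_1Q_0,\partial_2Q_0\}$. If $f\perp Q_0$ and $\langle f,L_+f\rangle=0$, then $L_+f\in\R Q_0=\R L_+\Lambda Q_0$. This settles the case $m=1$. Since $L_+$ has only one negative direction and $L_+Q_0=-2a_*Q_0^3$, we also have $L_+\ge0$ on $\{Q_0^3\}^\perp$.

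For $a=a^0$, the pair $(Q_0,Q_0)$ is a profile with $\mu=(1,1)$. With $\bar f=c_1f_1+c_2f_2$,
$$
(f,\cL f)=\langle\bar f,L_+\bar f\rangle+c_1c_2\langle f_1-f_2,\tilde L(f_1-f_2)\rangle,\qquad\tilde L=L_++2a_{12}^0Q_0^2 .
$$
So this profile is nondegenerate.

For $a$ near $a^0$, we solve \eqref{profile} with matrix $\varkappa a$, together with $\|Q_\sigma\|_{L^2}=1$ and $c\cdot\mu=1$. The unknowns are $(Q,\mu,\varkappa)\in (H^2_{\rm rad})^2\times\R^3$. The linearization is Fredholm of index zero, and its kernel is given by
$$
(\cL f)_\sigma+\dot\mu_\sigma Q_0=\dot\varkappa a_*Q_0^3,\qquad f\in\cT\text{ radial},\qquad c\cdot\dot\mu=0 .
$$
Pairing with $\Lambda Q$ gives $\dot\varkappa=0$. Pairing with $f$ then gives $f=x\Lambda Q$ with $x\in\R$. Hence $\dot\mu=2x\mu$, and so $x=0$. The implicit function theorem applies. The number $-\mu_\sigma$ remains the lowest eigenvalue of $-\Delta-V_\sigma$, so $Q_\sigma>0$. By continuity, the second variation remains positive definite on a subspace of $\cT$ of codimension three. Its null space contains $\cK$, so the new profile is nondegenerate.

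By local uniqueness, the smooth function $\mu_1-\mu_2$ vanishes on the hyperplane $(ac)_1=(ac)_2$. It remains to show that its transversal derivative at $a^0$ is not zero. Differentiate in a direction with $(\dot ac)_1-(\dot ac)_2=1$ and subtract the two equations. For $f=\dot Q_1-\dot Q_2\perp Q_0$ we obtain
$$
\tilde Lf+(\dot\mu_1-\dot\mu_2)Q_0=Q_0^3 .
$$
Suppose that $\dot\mu_1=\dot\mu_2$, and write $f=f_0+xQ_0$ with $f_0\perp Q_0^3$. Since $\tilde LQ_0\in\R Q_0^3$, we get $\langle f_0,\tilde Lf_0\rangle=0$, so $f_0=0$. Then $f=0$, which contradicts the equation.
\end{proof}

\subsection{The Radius}

Put $s(t)=\int_0^t\lambda^{-2}$ and $\eta=\eps/\lambda$. A prime denotes $\dd/\dd s$.

\begin{lemma}\label{lem:ode}
For $0\le s\le s(T)$ we have
\begin{gather}
C^{-1}\eps\le\eta\le C\eps^{1/2},\qquad|(\eta^2)'|\le C\eps^{3/2},\qquad|(\eta^2)''|\le C\eps^2,\label{eta1}\\
s(T)\le C\eps^{-1/2},\qquad\int_0^{s(T)}\frac{|\eta'|+\eps}{\eta}\,\dd s\le C\log N .\label{eta2}
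\end{gather}
The minima of $\lambda$ are as stated in Theorem \ref{thm:bounce}. If $\ell(t)\ne0$, then $u_\sigma^\lambda(t)\to S_\sigma(t)$ in $L^2$ and
\begin{equation}\label{s}
s(t)=\nu(t)\Pi(d)+E_0^{-1}\big(b-\dot\ell(t)/\ell(t)\big)+o(1),
\end{equation}
where the function $\Pi$ satisfies, for $d=o(\eps)$,
\begin{equation}\label{Pi}
\Pi(0)=\frac{2\varpi_0\,\eps^{-1/2}}{(BE_0)^{1/4}}+o(1),\qquad\partial_d\Pi(d)=(1+o(1))\frac{\varpi_2\,\eps^{-3/2}}{2(BE_0)^{3/4}} .
\end{equation}
\end{lemma}

\begin{proof}
Equation \eqref{ODE} has the first integral
$$
\dot\lambda^2+4\Omega^2\lambda^2+B\eps^2\lambda^{-4}-d\lambda^{-2}=E:=E_0+B\eps^2-d .
$$
Thus $Y=\lambda^{-2}$ satisfies $Y'=-2\dot\lambda/\lambda$, $(Y')^2=4P(Y)$ and $Y''=2\partial_YP(Y)$, where
$$
P(Y)=-B\eps^2Y^3+dY^2+EY-4\Omega^2 .
$$
The polynomial $\eps P(x/\eps)$ tends to $x(E_0-Bx^2)$, which has simple roots. Hence $P$ has roots $Y_\pm\sim\pm(E_0/B)^{1/2}/\eps$ and a third root $Y_0$. We have $Y_0\in[0,1]$ because $P(0)\le0\le P(1)$. The solution stays in $[Y_0,Y_+]$, and $|\dot\lambda|\le C$. This gives \eqref{eta1}.

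We say that a bounce occurs when $Y=Y_+$. Between two bounces $\lambda$ must reach $Y_0^{-1/2}\ge1$, so they are separated by a time at least $C^{-1}$. A full oscillation takes the $s$-time
$$
\Pi=\int_{Y_0}^{Y_+}\frac{\dd Y}{\sqrt{P(Y)}}=\frac2{\sqrt{B\eps}}\int_0^{\pi/2}\frac{\dd\phi}{\sqrt{x_0\cos^2\phi+x_+\sin^2\phi-x_-}},\qquad x_i=\eps Y_i .
$$
The $x_i$ are smooth functions of $(d/\eps,E,\Omega^2\eps)$ near $(0,E_0,0)$. At that point, the derivatives of $x_0$ and $x_\pm$ in the first variable are $0$ and $1/(2B)$. Now \eqref{Pi} follows from
$$
\int_0^{\pi/2}\frac{\dd\phi}{(1+\sin^2\phi)^{1/2}}=\varpi_0,\qquad\int_0^{\pi/2}\frac{\cos^2\phi\,\dd\phi}{(1+\sin^2\phi)^{3/2}}=\varpi_2 .
$$
Since there are boundedly many bounces, we also get the bounds on $s(T)$ and $\int|\eta'|/\eta$. For $\int(\eps/\eta)\dd s=\int\lambda\,\dd s=\int\lambda^{-1}\dd t$, choose a large constant $C_1$. The regions $\lambda\le C_1\sqrt\eps$ and $\lambda\ge 1/C_1$ contribute $O(1)$. In between we have $|\dot\lambda|\ge C^{-1}$, which gives $O(\log N)$.

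Next,
$$
\frac{\dd^2}{\dd t^2}\lambda^2+16\Omega^2\lambda^2=2E+2B\eps^2\lambda^{-4},\qquad\int_0^T\eps^2\lambda^{-4}\dd t=\int_0^{s(T)}\eta^2\dd s\le C\sqrt\eps .
$$
Therefore $\lambda^2\to\ell^2$ in $C^1[0,T]$. This gives $u^\lambda_\sigma(t)\to S_\sigma(t)$. It also shows that there is exactly one bounce near each zero of $\ell$, and no other. Finally, $\partial_YP=E_0+o(1)$ on bounded sets, so
$$
\int_{Y_0}^{Y(t)}\frac{\dd Y}{2\sqrt{P(Y)}}=\frac{|\dot\lambda(t)|}{E_0\lambda(t)}+o(1),
$$
and likewise at time $0$. Adding up the intervals of monotonicity of $Y$ gives \eqref{s}.
\end{proof}

\subsection{The Hamiltonian in the Moving Frame}

With $|n|=\sum_\sigma n_\sigma$, define $\Phi(s)$ by
\begin{equation}\label{lens}
\Psi_n(t,x)=\lambda^{-|n|}\exp\Big(\frac{i\dot\lambda}{4\lambda}\sum_j|x_j|^2\Big)\Phi\big(s(t),x/\lambda\big).
\end{equation}
Then $\Phi(s)$ is a Schwartz function, $\Phi(0)=\bigotimes_\sigma Q_\sigma^{\otimes n_\sigma}$, and $i\Phi'=K\Phi$, where
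$$
K=\sum_j\big(-\Delta_{y_j}+\omega|y_j|^2\big)-\frac1N\sum_{i<j}a_{\sigma_i\sigma_j}w_\eta(y_i-y_j),\qquad\omega=\frac{\lambda^3(\ddot\lambda+4\Omega^2\lambda)}4=\frac{B\eta^2}2-\frac d4 .
$$
For one-body operators $\mathsf A=(\mathsf A_\sigma)$, we write
$$
\Gamma(\mathsf A)=\frac1N\sum_j(\mathsf A_{\sigma_j})_j,\qquad\Gamma_0(\mathsf A)=\Gamma\big((\mathsf A_\sigma-\langle Q_\sigma,\mathsf A_\sigma Q_\sigma\rangle)_\sigma\big).
$$
Let $\mathfrak m_j$ be the Dirac mass at $y_j$ minus $Q_{\sigma_j}^2$. For a radial Schwartz function $\phi$, put
$$
\cW[\phi]=\frac1{2N^2}\sum_{i\ne j}a_{\sigma_i\sigma_j}\langle\mathfrak m_i,\phi_\eta\star\mathfrak m_j\rangle .
$$
We also introduce the potentials
$$
G_\sigma=\omega|y|^2+V_\sigma-\sum_\tau a_{\sigma\tau}\frac{n_\tau-1_{\sigma=\tau}}N\,w_\eta\star Q_\tau^2,\qquad U_j=G_{\sigma_j}-\frac1N\sum_{i\ne j}a_{\sigma_j\sigma_i}w_\eta\star\mathfrak m_i .
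$$
The function $U_j$ depends on the particles other than $j$. If $K_{\hat\jmath}$ is the Hamiltonian of those particles, then
\begin{align}
K/N&=\Gamma(L)-\cW[w]+\Gamma_0(G)+\text{a scalar function of }s,\label{K1}\\
K&=K_{\hat\jmath}+(L_{\sigma_j}-\mu_{\sigma_j})_j+U_j(y_j).\label{K2}
\end{align}

With the convention $\widehat w(0)=1$, we have $\widehat w(\xi)=1-m_w|\xi|^2+O(|\xi|^4)$, and this expansion can be differentiated. Hence
\begin{equation}\label{G}
G=\eta^2g+g^0+O_{H^3}(\eps^2+N^{-1}),\qquad G'=(\eta^2)'\big(g+O_{H^3}(\eps)\big),
\end{equation}
where
$$
g_\sigma=\frac B2|y|^2-m_w\Delta V_\sigma,\qquad g^0_\sigma=-\frac d4|y|^2-\sum_\tau a_{\sigma\tau}\delta_\tau Q_\tau^2 .
$$
The constants $B$ and $d$ were chosen so that
\begin{equation}\label{orth}
gQ\perp\cK\qquad\text{and}\qquad g^0Q\perp\cK .
\end{equation}
Indeed, orthogonality to $\partial_iQ$ follows from parity. Differentiating $I$ and $A$ along dilations of $Q$ gives $(|y|^2Q,\Lambda Q)=-I$ and $-(Q\Delta V,\Lambda Q)=A$. Pairing $(\cL\Lambda Q)_\tau=-2\mu_\tau Q_\tau$ with $Q_\tau$ gives $\sum_\sigma a_{\sigma\tau}c_\sigma\int Q_\tau^2Q_\sigma\Lambda Q_\sigma=\mu_\tau$. These three identities prove \eqref{orth}.

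By \eqref{coercive}, \eqref{orth} and elliptic regularity, there is a Schwartz function $h\in\cT\ominus\cK$ such that
\begin{equation}\label{h}
q\cL h=q(gQ).\qquad\text{We put }D=(h,gQ)=(h,\cL h).
\end{equation}

\section{From the Quantum Energy to the Linearized NLS Energy}\label{sec:static}

In this section $s$ is fixed, and $\Phi\in\mathcal H_n$ is any normalized function with $\nabla\Phi,|y|\Phi\in L^2$. We write $\av\cdot$ for expectations in $\Phi$. The empirical probability measure of the particles of species $\sigma$ is denoted by $\pi_\sigma$.

\subsection{A de Finetti Estimate}

We regard the positions as random variables with law $|\Phi|^2$, and put $\varsigma=N^{-1/2+\kappa}$.

\begin{lemma}\label{lem:dF}
After adding a fair coin to the probability space, there are random probability densities $\rho_\sigma=u_\sigma^2$, with $u_\sigma\ge0$, which have the following properties.
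\begin{itemize}
\item[(i)] $\E\rho_\sigma$ is the law of a particle of species $\sigma$, and $\E\|\rho_\sigma-\pi_\sigma\|_{H^{-3}}^k\le C_kN^{-k/2}$ for all $k\ge2$.
\item[(ii)] If particle $j$ has species $\sigma$, then for almost every $y_j$,
$$
\E\big|\nabla(u_\sigma/Q_\sigma)(y_j)\big|^2\le\int\big|\nabla_{y_j}\big(|\Phi|/Q_\sigma(y_j)\big)\big|^2\prod_{i\ne j}\dd y_i .
$$
\item[(iii)] If particles $i\ne j$ have species $\sigma,\tau$, and $|\phi|,|\psi|\le1$, then
$$
\big|\E\,\phi(y_i)\psi(y_j)-\E\,\rho_\sigma(\phi)\rho_\tau(\psi)\big|\le C\varsigma\,\E\min\{\varsigma,|\rho_\sigma(\phi)|\}+CN^{-10}.
$$
\end{itemize}
Here $\rho(\phi)=\int\phi\rho$, and the constants do not depend on $\Phi$.
\end{lemma}

\begin{proof}
In each species, fix three disjoint blocks of $l=\lfloor\min_\sigma n_\sigma/3\rfloor$ particles. Let $\pi_\sigma^1,\pi_\sigma^2,\pi_\sigma^3$ be their empirical measures. Let $\mathcal F_1$ be generated by the first blocks of all species, and $\mathcal F_2$ by the first two blocks. For $p=1,2$, put $\rho^p_\sigma=\E[\pi_\sigma^3|\mathcal F_p]$. By symmetry, this is the conditional law of any particle of species $\sigma$ which has not been revealed. The coin chooses between $\rho=\rho^1$ and $\rho=\rho^2$.

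Given the unordered configuration of each species, a block is a sample without replacement. By Hoeffding's inequality \cite{Hoe}, the mean of such a sample of $l$ numbers in $[-1,1]$ differs from the population mean by more than $x$ with probability at most $2e^{-lx^2/2}$. Moreover,
$$
\rho_\sigma^p(\phi)-\pi^1_\sigma(\phi)=\E\big[\pi_\sigma^3(\phi)-\pi^1_\sigma(\phi)\big|\mathcal F_p\big].
$$
Hence the values at $\phi$ of any two of $\pi_\sigma,\pi_\sigma^1,\pi_\sigma^2,\pi_\sigma^3,\rho_\sigma^1,\rho_\sigma^2$ differ by at most $C_kN^{-1/2}$ in $L^k(\mathbb P)$. Taking plane waves for $\phi$ and using Minkowski's inequality, we obtain (i).

If the revealed positions $\mathbf y$ have density $\mathsf p(\mathbf y)$, then $\sqrt{\mathsf p(\mathbf y)}\,u_\sigma(y)=\|\Phi(y,\mathbf y,\cdot)\|_{L^2}$. Since the gradient of a norm is bounded by the norm of the gradient, (ii) follows.

For (iii), let $\Delta=\rho_\sigma^2(\phi)-\rho^1_\sigma(\phi)$, so that $\E[\Delta|\mathcal F_1]=0$. By symmetry, $\E\,\phi(y_i)\psi(y_j)=\E\,\rho_\sigma^2(\phi)\pi_\tau^2(\psi)$. Therefore
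\begin{align*}
\E\,\phi(y_i)\psi(y_j)-\E\,\rho_\sigma^1(\phi)\rho^1_\tau(\psi)&=\E\big[\Delta\,(\pi_\tau^2(\psi)-\rho^1_\tau(\psi))\big],\\
\E\,\rho_\sigma^2(\phi)\rho_\tau^2(\psi)-\E\,\rho_\sigma^1(\phi)\rho^1_\tau(\psi)&=\E\big[\Delta\,(\rho_\tau^2(\psi)-\rho^1_\tau(\psi))\big].
\end{align*}
Outside an event of probability $CN^{-10}$, each factor on the right is at most $\varsigma$ in modulus. We conclude by using also $|\Delta|\le|\rho_\sigma^1(\phi)|+|\rho^2_\sigma(\phi)|$.
\end{proof}

\subsection{Modulation Near the Profile}

For $z=(z_0,z_1)\in\R\times\R^2$, let $Q^z(y)=e^{z_0}Q(e^{z_0}y+z_1)$. Let $\mathsf P$ be the orthogonal projection onto $\cT\ominus\cK$. The next lemma assumes no bound on the kinetic energy.

\begin{lemma}\label{lem:mod}
Let $u\in H^1$ have nonnegative normalized components, and suppose that $\zeta=\|u^2-Q^2\|_{H^{-3}}$ is small enough. Then $u=Q^z+v$, where
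$$
|z|\le C\min\{\zeta^{1/56},\zeta+\|v\|_{L^2}\},\qquad\|v-\mathsf Pv\|_{H^1}+\|v^2\|_{L^2}\le C\zeta^{1/56}\|v\|_{H^1}.
$$
\end{lemma}

\begin{proof}
Suppose first that $\|u-Q\|_{H^1}>\zeta^{-1/24}$. We take $z=0$. Testing $u^2-Q^2$ against a bump function shows that $u^2$ has mass at most $C\zeta^{1/2}$ in every square of side $\zeta^{1/4}$. Summing the Gagliardo--Nirenberg inequality over such squares gives
$$
\|u\|_{L^4}^4\le C\big(1+\zeta^{1/2}\|\nabla u\|_{L^2}^2\big).
$$
Also, $\|v-\mathsf Pv\|_{H^1}\le C\|v\|_{L^2}\le C$. Since $1\le\zeta^{1/24}\|v\|_{H^1}$, the claim follows.

In the remaining case, we use that multiplication maps $H^1\times H^1$ boundedly into $H^p$ for every $p<1$. By interpolation,
$$
\|u^2-Q^2\|_{L^2}\le\zeta^{1/7}\|u^2-Q^2\|_{H^{1/2}}^{6/7}\le C\zeta^{1/14}.
$$
As $(u-Q)^2\le|u^2-Q^2|$, we get $\|u-Q\|_{L^4}\le C\zeta^{1/28}$. By normalization,
$$
\|u_\sigma-Q_\sigma\|_{L^2}^2=-2\langle Q_\sigma,u_\sigma-Q_\sigma\rangle\le C\zeta^{1/28}.
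$$
The implicit function theorem now gives $z$ with $v\perp\cK$ and $|z|+\|v\|_{L^2}\le C\zeta^{1/56}$. The bounds on $v$ follow from $\|v^2\|_{L^2}\le C\|v\|_{L^2}\|v\|_{H^1}$ and
$$
\langle Q_\sigma,v_\sigma\rangle=\langle Q_\sigma-Q_\sigma^z,v_\sigma\rangle-\tfrac12\|v_\sigma\|^2_{L^2}.
$$
Finally, $|z|\le C\|(Q^z)^2-Q^2\|_{H^{-3}}\le C(\zeta+\|v\|_{L^2})$.
\end{proof}

\subsection{Energy Estimates}

Let $R=\log^2N$. We define the multiplication operators
\begin{gather*}
X=\|\pi-Q^2\|_{H^{-3}},\qquad Z=X^2+\Gamma\big((|y|-R)_+^2\big),\qquad W=N^{-10}\exp(N^\kappa X^2),\\
\cY=\|w_\eta\star(\pi-Q^2)\|_{L^2}^2+\eps^2+N^{-1}\eta^{-2},
\end{gather*}
and the weighted fraction of excited particles
$$
\cN=\Gamma\big(q(1-\Delta+|y|^2)q\big).
$$
The operator $W$ is the wall mentioned above. Dirac masses and their first derivatives are bounded in $H^{-3}(\R^2)$. Hence $X\le C$, and the gradients in all variables satisfy
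\begin{equation}\label{grad}
N|\nabla Z|^2\le CZ,\qquad N|\nabla W|^2\le CN^{2\kappa}W^2 .
\end{equation}
From the definitions and \eqref{G}, we also have the pointwise bounds
\begin{equation}\label{U}
\|U_jQ_{\sigma_j}\|_{L^2}^2+\|U_jh_{\sigma_j}\|_{L^2}^2\le C\cY,\qquad|\Gamma_0(\phi)|\le C\|\phi\|_{H^3}X .
\end{equation}

Let $u$ be given by Lemma \ref{lem:dF}, and put $r=u^2-Q^2$ and $\zeta=\|r\|_{H^{-3}}$. We call $u$ \emph{good} if $\zeta\le N^{-\kappa/3}$, and then decompose $u=Q^z+v$ by Lemma \ref{lem:mod}. Otherwise we call $u$ \emph{bad} and take $z=0$, $v=u-Q$. In both cases we set $f=\mathsf Pv$ and $e=\|v\|_{H^1}$. By Lemma \ref{lem:dF}(i), and since $W\ge N^{10}$ when $X\ge N^{-\kappa/3}/2$,
\begin{equation}\label{bad}
\E\zeta^2\le2\av Z+CN^{-1},\qquad\mathbb P(\text{bad})\le CN^{-10}(1+\av W).
\end{equation}
Define
$$
\cJ=\av{\Gamma(L)}-\E\sum_\sigma\frac{n_\sigma}N\langle u_\sigma,L_\sigma u_\sigma\rangle .
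$$
By \eqref{gap} and Lemma \ref{lem:dF}(ii), $N\cJ\ge\|\nabla\Phi\|^2-\|\nabla|\Phi|\|^2$. Consequently, for every real vector field $\mathbf v$ on the configuration space,
\begin{equation}\label{current}
\Big|\int\mathbf v\cdot{\rm Im}(\overline\Phi\nabla\Phi)\Big|\le\cJ^{1/2}\av{N|\mathbf v|^2}^{1/2}.
\end{equation}
Finally, let $\tilde w=-2w-y\cdot\nabla w$, so that $\eta\partial_\eta w_\eta=\tilde w_\eta$. The error terms will be collected in
$$
\cR=\iota\big(\E e^2+\eps^2+\av W\big)+N^{-1+5\kappa},\qquad\iota=N^{-\kappa/168}.
$$
Note that $\eps R^2\le\iota$, and that $\zeta^{1/56}\le\iota$ for good $u$.

\begin{lemma}\label{lem:static}
We have
\begin{align}
\av{\Gamma(L)-\cW[w]}&=\cJ+\E(f,\cL f)+O\big(\eps\av Z+\cR\big),\label{a}\\
\av{\Gamma_0(G)}&=2\eta^2\,\E(gQ,f)+O\big(|\delta|\,\E e+\eps\av Z+\cR\big),\label{b}\\
|\av{\cW[\tilde w]}|&\le C\big(\eta^2\av Z+\cR\big),\label{c}\\
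\av\cY&\le C\big(\av Z+\E e^2+\eps^2+N^{-1}\eta^{-2}+\cR\big),\label{d}\\
\av\cN&\le C\big(\av Z+R^2(\cJ+\E e^2)+N^{-1}\big).\label{e}
\end{align}
\end{lemma}

\begin{proof}
\emph{Step 1: pair terms.} Let $\phi$ be a fixed radial Schwartz function, and let particles $i\ne j$ have species $\sigma,\tau$. We claim that
\begin{equation}\label{pair}
\E\langle\mathfrak m_i,\phi_\eta\star\mathfrak m_j\rangle=\E\langle r_\sigma,\phi_\eta\star r_\tau\rangle+O(\cR).
\end{equation}
The one-particle terms agree by Lemma \ref{lem:dF}(i). By Lemma \ref{lem:dF}(iii) for plane waves, the difference is at most
$$
C\varsigma\,\E\int|\widehat\phi(\eta\xi)|\min\{\varsigma,|\widehat\rho_\sigma(\xi)|\}\,\dd\xi+CN^{-8}.
$$
Write $\rho=(Q^z)^2+v(2Q^z+v)$. The first part is bounded in the Schwartz space, so it contributes at most $C\varsigma^{2-\kappa}\le CN^{-1+3\kappa}$. For the second part we use $|\widehat\phi(\eta\xi)|\le CN^\kappa(1+|\xi|)^{-\kappa}$ and the Cauchy--Schwarz inequality. It contributes at most
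$$
C\varsigma N^\kappa\,\E\|v(2Q^z+v)\|_{H^{1-\kappa/2}}\le CN^{-1/2+2\kappa}\,\E(e+e^2)\le C\big(N^{-\kappa}\E e^2+N^{-1+5\kappa}\big).
$$
This proves \eqref{pair}. The left sides of \eqref{a}--\eqref{d} are now reduced to averages of functionals of $u$. In \eqref{d}, the diagonal terms $i=j$ contribute $O(N^{-1}\eta^{-2})$.

\emph{Step 2: good $u$.} We have $\|r-v^2\|_{H^1}\le C(\zeta+e)$ and $\|v^2\|_{L^2}\le C\iota e$. Thus
\begin{equation}\label{r}
\|u-Q\|_{H^1}^2+\|r\|_{L^2}^2\le C(\zeta^2+e^2),\qquad\int\min\{1,|\eta\xi|^2\}|\widehat r(\xi)|^2\dd\xi\le C(\eta^2\zeta^2+\iota e^2).
\end{equation}
Both $1-\widehat w(\xi)$ and the Fourier transform of $\tilde w$ are $O(\min\{1,|\xi|^2\})$. With \eqref{bad}, this gives the contribution of good $u$ to \eqref{c} and \eqref{d}.

In \eqref{a}, the bounds \eqref{r} allow us to replace $w_\eta$ by a Dirac mass, and $n_\sigma/N$ and $(n_\sigma-1)/N$ by $c_\sigma$. The cost is $O(\eps\zeta^2+\iota e^2)$. What remains is
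$$
\sum_\sigma c_\sigma\langle u_\sigma,L_\sigma u_\sigma\rangle-\frac12\sum_{\sigma,\tau}a_{\sigma\tau}c_\sigma c_\tau\int r_\sigma r_\tau=\mathcal E(u)-\mathcal E(Q)=\mathcal E(u).
$$
The same identity holds around the solution $Q^z$, whose energy is also zero. There, $\langle u_\sigma,L_\sigma u_\sigma\rangle$ is replaced by $\langle v_\sigma,L_\sigma v_\sigma\rangle+O(|z|e^2)$, and $r$ by $2Q^zv+v^2$. Lemma \ref{lem:mod} then gives $\mathcal E(u)=(f,\cL f)+O(\iota e^2)$, as required for \eqref{a}.

For \eqref{b}, note that $\av{\Gamma_0(G)}=\E\sum_\sigma(n_\sigma/N)\int G_\sigma r_\sigma$. Let $\phi=\eta^2g+g^0$, so that $|\phi|\le C\eps(1+|y|^2)$. By \eqref{orth},
$$
\sum_\sigma c_\sigma\int\phi_\sigma\big((Q^z_\sigma)^2-Q_\sigma^2\big)=O(\eps|z|^2).
$$
Furthermore, $2(\phi Q^z,v)=2\eta^2(gQ,f)+O(|\delta|e+\eps\iota e)$, and
$$
\int|\phi|v^2\le C\eps\Big(R^2e^2+\int(|y|-R)_+^2u^2+N^{-10}\Big).
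$$
The last integral has mean at most $C\av Z$. The remainder in \eqref{G} and the replacement of $n_\sigma/N$ by $c_\sigma$ cost an additional $O(\eps^2(\zeta+e)+N^{-1})$. All these errors are allowed in \eqref{b}.

\emph{Step 3: bad $u$.} Now $\langle r_\sigma,\phi_\eta\star r_\tau\rangle=O(N^2)$ for the kernels of Step 1. Since $v-f$ is bounded in the Schwartz space, both $(f,\cL f)$ and $\sum_\sigma(n_\sigma/N)\langle u_\sigma,L_\sigma u_\sigma\rangle$ equal $\sum_\sigma c_\sigma\|\nabla v_\sigma\|^2+O(1+\eps e^2)$. Also, $(gQ,f)=O(1)$ and
$$
\Big|\int G_\sigma r_\sigma\Big|\le C\eps\Big(R^2+\int(|y|-R)_+^2u^2\Big).
$$
Hence the bad event adds at most $CN^2\,\mathbb P(\text{bad})$ to the errors already present. This is $O(\cR)$ by \eqref{bad}, and \eqref{a}--\eqref{d} are proved.

\emph{Step 4: proof of \eqref{e}.} We drop the index $\sigma$ and put $\phi=\min\{|y|,R\}$. For a one-body function $\psi$, \eqref{gap} and the boundedness of $V\phi^2$ give
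$$
\mu\|\phi q\psi\|^2\le\langle\phi q\psi,L\phi q\psi\rangle+C\|q\psi\|^2\le2\int\phi^2Q^2|\nabla(\psi/Q)|^2+C\|q\psi\|^2 .
$$
Using \eqref{gap} again and the decay of $Q$, we obtain
$$
\langle q\psi,(1-\Delta+|y|^2)q\psi\rangle\le C\int(1+\phi^2)Q^2|\nabla(\psi/Q)|^2+C\int\big((|y|-R)_+^2+N^{-10}\big)|\psi|^2 .
$$
Apply this to each variable of $\Phi$. Since Lemma \ref{lem:dF}(ii) holds pointwise, replacing $\Phi$ by $u$ in the first term on the right costs at most $CR^2\cJ$. Finally, $|\nabla Q|\le CQ$ implies, for good and bad $u$,
$$
\int(1+\phi^2)Q^2|\nabla(u/Q)|^2\le C\int(1+\phi^2)\big(|\nabla(u-Q)|^2+|u-Q|^2\big)\le C(\zeta^2+R^2e^2).\qedhere
$$
\end{proof}

\subsection{The Lyapunov Operator}

For $k\in\cT$, let $\mathsf A_k=i(\kb Qk-\kb kQ)$, componentwise. The adiabatic corrector is $\cB=\Gamma(\mathsf A_h)$, with $h$ as in \eqref{h}.

\begin{lemma}\label{lem:B}
We have $\cB^2\le C(\cN+N^{-1})$. Moreover, there is a sequence $o_N\to0$, independent of $\Phi$ and $s$, such that
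$$
\eps^{3/2}|\av\cB|\le o_N\big(\cJ+\eps\av\cN+\eps^2\big).
$$
\end{lemma}

\begin{proof}
Write $\cB=\mathsf C+\mathsf C^*$ with $\mathsf C=\Gamma(i\kb Qh)$. Then $\|\mathsf C\Phi\|^2\le C\av\cN$ and $\|[\mathsf C,\mathsf C^*]\|\le C/N$. This proves the first claim.

For real vector fields $\mathbf v_\sigma\in C_c^\infty(\R^2)$, let $\mathsf D=\mathbf v\cdot\nabla+\frac12{\rm div}\,\mathbf v$ and $k=\mathsf DQ={\rm div}(\mathbf vQ^2)/(2Q)$. If $\psi$ is orthogonal to all such $k$, then $\nabla(\psi/Q)=0$. Thus these $k$ are dense in $\cT$. We have $\mathsf A_k=-i\mathsf D+iq\mathsf Dq$, and $\av{\Gamma(-i\mathsf D)}$ is bounded by \eqref{current}. Therefore
$$
|\av\cB|\le C\|h-k\|_{L^2}\av\cN^{1/2}+C_{\mathbf v}\big(\cJ^{1/2}+\av\cN\big).
$$
The second claim follows with $o_N=\inf_{\mathbf v}(C\|h-k\|_{L^2}+2C_{\mathbf v}\sqrt\eps)$.
\end{proof}

We now set
$$
\vartheta_N=o_N^{1/2}+(\delta_N/\eps)^{1/2}+\frac1{\log N},\qquad\Elo=\vartheta_N\eps^2+N^{-1+6\kappa},\qquad\Ehi=N^{-2\kappa}\eps .
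$$
Then $\vartheta_N\to0$ and $\Elo/\Ehi\to0$. With a large constant $M$, we define
\begin{align*}
F_1&=\Gamma(L)-\cW[w]+\Gamma_0(G)+D\eta^4+M\eps Z+W+\Elo,\\
F&=F_1-(\eta^2)'\cB .
\end{align*}

\begin{lemma}\label{lem:F}
If $M$ is large enough, then
\begin{gather}
\cJ+\eps\av{Z+\cN}+\eps^{3/2}|\av\cB|+\Elo\le C\av F,\label{F1}\\
\cY\le C\big(\eps^{-1}F+N^{-1}\eta^{-2}\big),\qquad\pm\cW[\tilde w]\le C\Big(\frac{\eta^2}\eps+\frac1{\log N}\Big)F,\label{F2}\\
W^2\le C(F^2+\eps^2F).\label{F3}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{h} and \eqref{coercive},
$$
(f,\cL f)+2\eta^2(gQ,f)+D\eta^4=\big(f+\eta^2h,\cL(f+\eta^2h)\big)\ge C^{-1}\|f+\eta^2h\|_{H^1}^2 .
$$
By Lemma \ref{lem:mod} and \eqref{bad},
$$
\E e^2\le C\big(\E\|f+\eta^2h\|_{H^1}^2+\eps^2+N^{-10}\av W\big).
$$
Also, $|\delta|\,\E e\le\vartheta_N^2(\E e^2+\eps^2)$ and $\iota=o(\vartheta_N)$. Hence \eqref{a} and \eqref{b} give, for large $M$,
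\begin{equation}\label{F1low}
\av{F_1}\ge\cJ+C^{-1}\E\|f+\eta^2h\|_{H^1}^2+\eps\av Z+\tfrac12\av W+\tfrac12\Elo .
\end{equation}
It follows that $\E e^2+\eps^2\le C\av{F_1}\log N$, and so $\cR\le\av{F_1}/\log N$. Then \eqref{c}--\eqref{e} give $\eps\cN\le CF_1$ and \eqref{F2}, with $F_1$ in place of $F$. Lemma \ref{lem:B} now shows that $\pm\eps^{3/2}\cB\le Co_N^{1/2}F_1$. Thus $F_1/2\le F\le2F_1$, and \eqref{F1} and \eqref{F2} follow.

The operator $F_1$ is $-N^{-1}\Delta$ plus a multiplication operator. The IMS formula, \eqref{grad} and \eqref{F1low} give
$$
{\rm Re}\langle W\Phi,F_1\Phi\rangle\ge\langle\sqrt W\Phi,F_1\sqrt W\Phi\rangle-CN^{2\kappa-2}\av W\ge\tfrac12\|W\Phi\|^2 .
$$
Therefore $\|W\Phi\|\le2\|F_1\Phi\|\le2\|F\Phi\|+C\eps^{3/2}\|\cB\Phi\|$. Since $\eps\cB^2\le CF$ by Lemma \ref{lem:B} and \eqref{F1}, we obtain \eqref{F3}.
\end{proof}

\section{The Many-Body System Through the Collapse}\label{sec:dyn}

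\subsection{Proof of Theorem \ref{thm:bounce}}

We increase $M$ so that $\omega+M\eps\ge\eps$. For fixed $N$, the operator $F$ is then a harmonic oscillator plus a potential of at most linear growth and a bounded operator. It is self-adjoint on
$$
\mathcal D=\{\Phi\in\mathcal H_n:\Delta\Phi,\ |y|^2\Phi\in L^2\},
$$
and it is smooth in $s$ as a map $\mathcal D\to\mathcal H_n$. The operator $K$ is also defined on $\mathcal D$. Commutators are understood as quadratic forms on $\mathcal D$.

\begin{lemma}\label{lem:der}
There is a function $\chi\ge0$ with $\int_0^{s(T)}\chi\,\dd s\le C$ such that
$$
\pm\big(F'+i[K,F]\big)\le\chi\,F(1+F/\Ehi).
$$
\end{lemma}

\begin{proof}
We take $\chi=C\big(\sqrt\eps+|\eta'|/(\eta\log N)\big)$, whose integral is bounded by \eqref{eta2}. By \eqref{K1}, the sum of the first three terms of $F_1$ commutes with $K$. Hence
\begin{align}
F'+i[K,F]={}&\Gamma_0(G')+(\eta^2)'\big(2D\eta^2-i[K,\cB]\big)\label{line1}\\
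&-\frac{\eta'}\eta\cW[\tilde w]-(\eta^2)''\cB+M\eps\,i[K,Z]+i[K,W].\label{line2}
\end{align}

The first two terms in \eqref{line2} are $O(\chi F)$ by \eqref{eta1}, \eqref{F1} and \eqref{F2}. For the other two, \eqref{current} and \eqref{grad} give, in any normalized state,
\begin{align*}
\eps|\av{i[K,Z]}|&\le C\eps\,\cJ^{1/2}\av Z^{1/2}\le C\sqrt\eps\,\av F,\\
|\av{i[K,W]}|&\le CN^\kappa\cJ^{1/2}\av{W^2}^{1/2}\le C\sqrt\eps\,\big(\cJ+\av{W^2}/\Ehi\big)\le C\sqrt\eps\,\av{F+F^2/\Ehi}.
\end{align*}
In the last step we used \eqref{F3} and $\eps^2\le\Ehi$.

It remains to exhibit the cancellation in \eqref{line1}. We use \eqref{K2}, fix all positions except $y_j$, and drop the indices. Since $LQ=0$,
\begin{align*}
i[L+U,\mathsf A_h]&=\kb{Lh}Q+\kb{Uh}Q-\kb{UQ}h+{\rm h.c.}\\
&=\big(\kb{Lh}Q+{\rm h.c.}\big)+2\langle Q,Uh\rangle+O\big(q+\|Uh\|^2+\|UQ\|^2\big).
\end{align*}
Indeed, $h=qh$, so each omitted term has a factor $q$ on one side.

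Let $\phi_\sigma=2\sum_\tau a_{\sigma\tau}c_\tau Q_\tau h_\tau$. Equation \eqref{h} says that $Lh=q((g+\phi)Q)$. Since $|g+\phi|\le C(1+|y|^2)$,
$$
\Gamma\big(\kb{Lh}Q+{\rm h.c.}\big)=\Gamma_0(g+\phi)+O(\cN).
$$
On the other hand, the definition of $U_j$, \eqref{G} and \eqref{U} give
$$
\frac2N\sum_j\langle Q_{\sigma_j},U_jh_{\sigma_j}\rangle=2D\eta^2-\Gamma_0(\phi)+O\big(\eps X+|\delta|+\eps^2+N^{-1}\big).
$$
Summing over $j$ and using \eqref{U} again, we find
$$
i[K,\cB]=\Gamma_0(g)+2D\eta^2+O\big(\cN+\cY+X^2+|\delta|+\eps^2+N^{-1}\big).
$$
Also, $\Gamma_0(G')=(\eta^2)'(\Gamma_0(g)+O(\eps X))$ by \eqref{G}. The main terms in \eqref{line1} therefore cancel. Since $\eps(|\delta|+\eps^2+N^{-1})\le C\Elo$, Lemma \ref{lem:F} bounds the rest by
$$
C|(\eta^2)'|\big(\eps^{-1}F+N^{-1}\eta^{-2}\big)\le C\sqrt\eps\,F+\frac{C|\eta'|}{N\eta}=O(\chi F).\qedhere
$$
\end{proof}

We return to the solution $\Phi(s)$ defined in \eqref{lens}. Put $\mathsf R=(1+F/\Ehi)^{-1}$ and $\tilde\Phi=\mathsf R\Phi\in\mathcal D$.

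\begin{lemma}\label{lem:prop}
For $0\le s\le s(T)$,
$$
\langle\tilde\Phi,F\tilde\Phi\rangle\le C\Elo,\qquad\|\Phi-\tilde\Phi\|^2\le C\frac{\Elo}{\Ehi},\qquad\|(\partial_s+iK)\tilde\Phi\|\le C\chi\Big(\frac{\Elo}{\Ehi}\Big)^{1/2}.
$$
\end{lemma}

\begin{proof}
Let $\tilde F=F\mathsf R=\Ehi(1-\mathsf R)$, so that $0\le\tilde F\le\Ehi$. Let $\mathsf T=\mathsf R(F'+i[K,F])\mathsf R$. By Lemma \ref{lem:der}, $\pm\mathsf T\le\chi\tilde F$. The resolvent identity gives
$$
(\partial_s+iK)\tilde\Phi=-\Ehi^{-1}\mathsf T\Phi,\qquad\frac{\dd}{\dd s}\langle\Phi,\tilde F\Phi\rangle=\langle\Phi,\mathsf T\Phi\rangle\le\chi\langle\Phi,\tilde F\Phi\rangle .
$$

In the product state $\Phi(0)$, the operators $\Gamma(L)$, $\cW[w]$, $\Gamma_0(G)$ and $\cB$ have expectation zero, and $\av Z\le C/N$. Moving one particle changes $X$ by at most $C/N$. The bounded differences inequality \cite{McD} thus gives $\mathbb P(X>CN^{-1/2}+x)\le e^{-Nx^2/C}$, and so $\av W\le CN^{-10}$. Since $\eta(0)=\eps$, the initial expectation of $F$ is at most $2\Elo$.

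By Gr\"onwall's lemma, $\langle\Phi,\tilde F\Phi\rangle\le C\Elo$ on $[0,s(T)]$. The three claims follow from
$$
\mathsf RF\mathsf R\le\tilde F,\qquad(1-\mathsf R)^2\le\tilde F/\Ehi,\qquad\|\mathsf T\Phi\|\le\chi\Ehi^{1/2}\langle\Phi,\tilde F\Phi\rangle^{1/2}.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bounce}]
Let particle $j$ have species $\sigma$. By \eqref{lens}, \eqref{F1} and Lemma \ref{lem:prop},
$$
1-\langle u_\sigma^\lambda,\gamma_\sigma u^\lambda_\sigma\rangle=\|(q_\sigma)_j\Phi\|^2\le C\langle\tilde\Phi,\cN\tilde\Phi\rangle+2\|\Phi-\tilde\Phi\|^2\le C\frac{\Elo}{\Ehi}\le CN^{8\kappa}\big(N^{-\beta}+N^{\beta-1}\big).
$$
As $\kappa$ can be arbitrarily small, this is \eqref{uniform}. The statement on the minima of $\lambda$ and the limit \eqref{reflected} follow from Lemma \ref{lem:ode}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:frag}}

The coherence between the species depends on the relative phases of wave functions with different populations. The next lemma determines these phases. We write $s_n(t)$ for $s(t)$, and $n-1_\sigma$ for the populations with one particle of species $\sigma$ removed.

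\begin{lemma}\label{lem:phase}
Let $\beta<1/2$. Then, uniformly for $0\le t\le T$ and $|\delta|\le\delta_N$,
$$
\big\|\Psi_n(t)-e^{i\mu_\sigma s_n(t)}u_\sigma^\lambda(t)\otimes\Psi_{n-1_\sigma}(t)\big\|\to0 .
$$
The tensor product is not symmetrized, and its first factor refers to any fixed particle $j$ of species $\sigma$.
\end{lemma}

\begin{proof}
Choose $\kappa$ so small that also $3\kappa<1/2-\beta$. Apply the transform \eqref{lens} to $\Psi_{n-1_\sigma}$, using the radius $\lambda$ which belongs to $n$. The result $\Phi_{\hat\jmath}$ solves $i\Phi_{\hat\jmath}'=K_{\hat\jmath}\Phi_{\hat\jmath}$. Put $\Xi=e^{i\mu_\sigma s}Q_\sigma\otimes\Phi_{\hat\jmath}$. Then $\Xi(0)=\Phi(0)$, and \eqref{K2} gives $(\partial_s+iK)\Xi=iU_j(y_j)\Xi$.

We use the Cauchy--Schwarz inequality first in $y_j$ and then in the other variables. By \eqref{U}, \eqref{F2} and Lemma \ref{lem:prop},
$$
|\langle U_j(y_j)\Xi,\tilde\Phi\rangle|\le C\langle\tilde\Phi,\cY\tilde\Phi\rangle^{1/2}\le C\big((\Elo/\eps)^{1/2}+N^{-1/2}\eta^{-1}\big).
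$$
Now integrate the derivative of $\langle\Xi,\tilde\Phi\rangle$. By \eqref{eta2} and Lemma \ref{lem:prop},
$$
|\langle\Xi,\Phi\rangle-1|\le C\Big(\frac{\Elo^{1/2}}\eps+\frac{\log N}{N^{1/2}\eps}+\Big(\frac{\Elo}{\Ehi}\Big)^{1/2}\Big)\le C\big(\vartheta_N^{1/2}+N^{\beta-1/2+3\kappa}\big).
$$
The right side tends to zero, and both vectors are normalized.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:frag}]
The component of $e^{-itH_N}\psi_0(0)^{\otimes N}$ with species $(\sigma_1,\dots,\sigma_N)$ is $\prod_j\sqrt{c_{\sigma_j}}$ times the fixed-population solution, up to the order of the variables. Let $n$ be the populations of $(\sigma_{k+1},\dots,\sigma_N)$. Under the weights $\prod_{j>k}c_{\sigma_j}$, the number $n_1$ is binomial with parameters $(N-k,c_1)$. From now on, $\E$ denotes this average.

With probability tending to one, $|n_1-c_1N|\le\sqrt N\log N$. We may thus work with $\delta_N=10N^{-1/2}\log N$, which is $o(\eps)$. By \eqref{s} and \eqref{Pi}, a bounded change of $n$ changes $s_n(t)$ by $O(N^{3\beta/2-1})+o(1)=o(1)$. Applying Lemma \ref{lem:phase} $k$ times and using Lemma \ref{lem:ode}, we obtain in norm
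$$
\Psi_{n+1_{\sigma_1}+\dots+1_{\sigma_k}}(t)=\Big(\bigotimes_{j=1}^ke^{i\mu_{\sigma_j}s_n(t)}S_{\sigma_j}(t)\Big)\otimes\Psi_n(t)+o(1).
$$
The last factor does not depend on $\sigma_1,\dots,\sigma_k$. Taking the partial trace and using \eqref{s} and \eqref{Pi} again, we find in trace norm
\begin{equation}\label{mixture}
\gamma_N^{(k)}(t)=\E\,P^{(k)}_{\theta_N(t)+\Theta(n_1)}(t)+o(1),\qquad\Theta(n_1)=(\mu_1-\mu_2)\nu(t)\big(\Pi(d)-\Pi(0)\big).
\end{equation}
Here we put $\Theta=0$ when $|\delta|>\delta_N$, and
$$
d=\frac4{IN}\big((\mu_1-\mu_2)(n_1-c_1N)-k\mu_2\big).
$$
The map $\theta\mapsto P_\theta^{(k)}(t)$ is a trigonometric polynomial with trace-class coefficients. It therefore suffices to find the limit of $\E e^{il\Theta}$ for each integer $l\ne0$.

If $\Sigma(t)=0$, then $\Theta=0$. Otherwise, \eqref{Pi} gives, uniformly for $|n_1-c_1N|\le2\sqrt N\log N$,
\begin{equation}\label{increment}
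\Theta(n_1+1)-\Theta(n_1)=(1+o(1))\Delta_N,\qquad\Delta_N=\frac{\Sigma(t)}{\sqrt{c_1c_2}}N^{3\beta/2-1},
\end{equation}
and
$$
\Theta(n_1)=(1+o(1))\,\Sigma(t)N^{(3\beta-1)/2}\,\frac{n_1-c_1N}{\sqrt{c_1c_2N}}+o(1).
$$
The central limit theorem now proves (i) and (ii).

If $1/3<\beta<1/2$, then $N^{-1/2}\ll\Delta_N\ll1$. The integer $j=\lfloor\pi/(|l|\Delta_N)\rfloor$ is $o(\sqrt N)$, so the laws of $n_1$ and $n_1+j$ are at total variation distance $o(1)$. By \eqref{increment}, the shift by $j$ multiplies $e^{il\Theta}$ by $-1+o(1)$. Hence $\E e^{il\Theta}=-\E e^{il\Theta}+o(1)$, that is, $\E e^{il\Theta}\to0$. Together with \eqref{mixture}, this proves (iii).
\end{proof}

\end{document}
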